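# An additive basis with a sublogarithmic representation function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a set $A$ of non-negative integers such that every $n\ge0$ is a sum of two elements of $A$, and the number of such representations is at most $(\log n)^{2/3+o(1)}$. This improves Erdős's 1956 bound $O(\log n)$ by a power of $\log n$. It also disproves the strong form of the Erdős–Turán conjecture, which asserts that Erdős's bound is best possible.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. For $A\subseteq\mathbb N$, let $r_A(n)$ be the number of pairs $(a,a')\in A^2$ with $a+a'=n$. We call $A$ a *basis* if $r_A(n)\ge1$ for all $n\in\mathbb N$.

Erdős and Turán [ET] conjectured that $r_A$ is unbounded whenever $r_A(n)\ge1$ for all large $n$. Answering a question of Sidon, Erdős [Er] showed by a random construction that some basis has $r_A(n)=O(\log n)$. Dubickas [Du] obtained the explicit constant $2e+\varepsilon$, but to my knowledge the order of magnitude has never been improved. The *strong Erdős–Turán conjecture* (see [Bl], [Ta]) asserts that it cannot be: every basis should satisfy
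$$\limsup_{n\to\infty} r_A(n)/\log n>0 .$$

Borwein, Choi and Chu [BCC] proved that every basis has $\sup r_A\ge8$. Bases that do better than $\log n$ on average are known. Ruzsa [Ru] found one for which $r_A$ has bounded mean square, and Chen [Ch] found one with $r_A(n)=2$ for almost all $n$.

In groups, by contrast, bases with bounded representation function often exist. This is so in $\mathbb Z$ [Na], and uniformly in finite cyclic groups [Ru], [DSZ] and in $F\times F$ for finite fields $F$ of odd order [Ru], [HH]. Konyagin and Lev [KL] proved it for every infinite abelian group $G$ with $|2G|=|G|$. We transfer enough of this phenomenon to $\mathbb N$ to pass the logarithmic threshold.

**Theorem 1.** *There is a basis $A\subseteq\mathbb N$ such that $r_A(n)\le(\log n)^{2/3+o(1)}$ as $n\to\infty$.*

Thus the strong Erdős–Turán conjecture is false. The theorem does not decide the original conjecture that $r_A$ must be unbounded.

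**Outline.** In Erdős's construction $r_A(n)$ is roughly Poisson. The integers $n\le N$ impose about $N$ unrelated conditions, which forces a mean of order $\log N$. We reduce the number of conditions.

We write $n$ in a mixed radix with $k\approx(\log n)^{1/3}$ large digits of about $k^2$ bits each, separated by small digits. On the large digits we place an algebraic basis with $k^{o(1)}$ representations. The small digits and the leading part are random. There are three difficulties.

1. *Carries.* There are exponentially many possible vectors of carries into the large digits. In Section 3 we construct a distribution of the small digits for which, given $n$, only $k^{1+o(1)}$ of them can occur. The random part then has to satisfy only $\exp(k^{2+o(1)})$ conditions.
2. *Neighbouring scales.* The algebraic basis changes as $k$ grows, and sums from consecutive bases must have small multiplicity. In Section 4 we arrange this by merging finite fields over large common subfields.
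3. *Distant scales.* Sums of elements of very different sizes are controlled by random labels, in Lemma 7.

The three-parabola basis in Section 4 is due to Ruzsa [Ru] and Haddad and Helou [HH]. Jain, Pham, Sawhney and Zakharov [JPSZ] used Ruzsa's sets as digits in a mixed radix to obtain an explicit basis with $r_A(n)=n^{o(1)}$. The random translates in Section 3 are in the spirit of the covering argument of Erdős and Rogers [ER].

All implied constants are absolute. The notation $o(1)$ refers to $k\to\infty$ or $s\to\infty$, and is uniform in all other variables.

## 2. Probabilistic tools

If $S$ is a sum of independent random variables with values in $[0,w]$, then $\mathbb E e^{S/w}\le e^{2\mathbb ES/w}$. Hence
$$\mathbb P(S\ge2\mathbb ES+wL)\le e^{-L}.\tag{1}$$
If the summands are indicators and $D$ is a positive integer, a union bound gives
$$\mathbb P(S\ge D)\le(\mathbb ES)^D.\tag{2}$$

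We use the Berry–Esseen theorem in the following form. Suppose that the $X_i$ are independent with total variance $v^2$, and that $\sum\mathbb E|X_i-\mathbb EX_i|^3\le Kv^2$ with $K\ge1$. Then $\sum X_i$ lies in any given interval of length $1$ with probability $O(K/v)$.

Now let $R$ be a random subset of a finite set $V$, containing each $v$ independently with probability $\pi(v)$. Consider a loopless directed graph on $V$. The *in-weight* and *out-weight* of a vertex are the sums of $\pi$ over its in-neighbours and its out-neighbours. Let $X$ be the number of arcs with both ends in $R$, and put $\mu=\mathbb EX$.

**Lemma 2.** *Suppose that all in-weights are at most $1$ and all out-weights are at most $\delta\le1$. Then, for $L>0$ and positive integers $D$,*
$$\mathbb P(X\le\mu/2)\le e^{-\mu/48},\qquad \mathbb P\big(X>3D(15\mu+L)\big)\le e^{-L}+|V|\delta^D .$$

*Proof.* Janson's inequality [JLR, Theorem 2.14] gives $\mathbb P(X\le\mu/2)\le\exp(-\mu^2/(8\Delta))$. Here $\Delta$ is the expected number of ordered pairs of arcs in $R$, not necessarily distinct, that share a vertex. Pairs with the same two ends contribute at most $2\mu$, and the others at most $4\mu$. This proves the first bound.

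By (2), except with probability $|V|\delta^D$, every vertex has fewer than $D$ out-neighbours in $R$. Suppose that this holds and that $X>3D(15\mu+L)$. Then more than $3(15\mu+L)$ vertices of $R$ have an out-neighbour in $R$. Choose one outgoing arc in $R$ for each of them.

The resulting graph has at most one cycle per component, so it is $3$-colourable. Keep the arcs whose tails have the most frequent colour. We obtain a *star forest* in $R$ with more than $15\mu+L$ arcs, that is, a set $F$ of arcs with distinct tails in which no tail is a head. Grouping arcs by their heads and summing over all star forests, we have
$$\sum_F e^{|F|}\,\mathbb P(F\text{ lies in }R)\le\prod_{v}\Big(1+\pi(v)\big(e^{e\cdot\operatorname{in}(v)}-1\big)\Big)\le e^{(e^e-1)\mu}\le e^{15\mu},$$
where $\operatorname{in}(v)$ is the in-weight. The second bound follows by Markov's inequality. ∎

## 3. Addition with few carry vectors

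For $i\ge1$ put
$$b_i=(i+2)^2,\qquad\sigma_i=b_i^2,\qquad\beta_i=\lceil5\log(i+1)\rceil,\qquad\ell_i=10\beta_i\sigma_i .$$
Let $\Gamma_k=\prod_{i\le k}\{0,\dots,\ell_i-1\}$ and $\mathcal C_k=\{0,1,2\}^k$. Note that $\log|\Gamma_k|=O(k\log k)$. For $\alpha\in\mathbb Z^k$ write $\ell\alpha=(\ell_i\alpha_i)_{i\le k}$.

A bar over a vector in $\mathbb Z^{k+2}$ denotes its first $k$ coordinates. A bar over a function on $\mathbb Z^{k+2}$ denotes its sum over the last two coordinates. Convolutions are taken in $\mathbb Z^k$.

**Proposition 3.** *For all large even $k$ there are functions $\omega_k:\mathbb Z^k\to[0,\infty)$, supported on $\prod_i[0,6\ell_i/5]$, with the following properties. Let $g$ be either of*
$$g_k=\omega_k*\omega_k,\qquad g_k'=(\ell_{k+1}\ell_{k+2})^{-1/2}\,\omega_k*\bar\omega_{k+2}.$$
*Then for every $u\in\Gamma_k$:*

(a) *at most $k^{1+o(1)}$ vectors $\alpha\in\mathbb Z^k$ satisfy $g(u+\ell\alpha-c)>0$ for some $c\in\mathcal C_k$;*

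(b) $\displaystyle\sum_\alpha\max_{c\in\mathcal C_k}g(u+\ell\alpha-c)\le k^{o(1)}$;

(c) $\displaystyle\sum_\alpha\min_{c\in\mathcal C_k}g_k(u+\ell\alpha-c)\ge1$.

Since $\omega_k(f)^2\le g_k(2f)$, part (b) also gives $\omega_k\le k^{o(1)}$.

*Proof.* **Step 1: a measure whose self-convolution is nearly flat on its support.**

Let $\varphi(y)=\binom{2y}{y}4^{-y}$ for $y\in\mathbb N$. Its generating function is $(1-t)^{-1/2}$, so $\sum_{y=0}^z\varphi(y)\varphi(z-y)=1$ for all $z\in\mathbb N$. Put $\tau_i=e^{-1/\sigma_i}$, and let $Y_i,Y_i'$ $(i\ge1)$ be independent, with
$$\mathbb P(Y_i=y)=\mathbb P(Y_i'=y)=(1-\tau_i)^{1/2}\varphi(y)\tau_i^y .$$
Then $Y_i+Y_i'$ is geometric: $\mathbb P(Y_i+Y_i'=z)=(1-\tau_i)\tau_i^z$. Consequently $Y_i/\sigma_i$ has mean in $[1/4,1/2]$ and variance $\asymp1$, and $\mathbb P(Y_i/\sigma_i>t)\le e^{-t}$. Conditionally on $Y_i+Y_i'=z$, the variable $Y_i$ has the discrete arcsine law $\varphi(y)\varphi(z-y)$, whose variance is $z(z+1)/8$.

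Write $Y=(Y_i)_{i\le k}$, $Y'=(Y'_i)_{i\le k}$ and $\|y\|=\sum_i y_i/\sigma_i$. The event
$$Y_i\le\beta_i\sigma_i\quad(i\le k),\qquad Y_i\le3\sigma_i\quad(i=k-1,k)\tag{3}$$
has probability at least $4/5$. By Chebyshev's inequality and the pigeonhole principle, there is $W_k\in[k/5,k]$ such that (3) and $W_k\le\|Y\|<W_k+1$ hold together with probability $\gg k^{-1/2}$. Let $\nu_k$ be the law of $Y$ conditioned on these two events. Put
$$Z_k=k^{-1/2}e^{2W_k}\prod_{i\le k}\sigma_i,\qquad Z_k'=k^{-1/2}e^{W_k+W_{k+2}}\prod_{i\le k}\sigma_i,$$
so that
$$\sqrt{Z_kZ_{k+2}}\asymp Z_k'\sqrt{\sigma_{k+1}\sigma_{k+2}}.\tag{4}$$

Let $(\nu,W,Z)$ denote either $(\nu_k,W_k,Z_k)$ or $(\bar\nu_{k+2},W_{k+2},Z_k')$. In both cases $\nu(y)\ll\sqrt k\,\mathbb P(Y'=y)$. On the support of $\nu$ we have $y_i\le\beta_i\sigma_i$ and $\|y\|=W+O(1)$; for $\bar\nu_{k+2}$ this uses the second condition in (3).

Consider a slab $\{z\in\mathbb N^k:\|z\|=W_k+W+O(1)\}$. Since $\sum1/\sigma_i<\infty$, each of its points satisfies
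$$\mathbb P(Y+Y'=z)=e^{-\|z\|}\prod_{i\le k}(1-\tau_i)\asymp\frac1{Z\sqrt k}.$$
By Berry–Esseen, $Y+Y'$ lies in the slab with probability $O(k^{-1/2})$. So the slab has $O(Z)$ points.

The support of $\nu_k*\nu$ lies in such a slab. For $z$ in this support, we have $z_i/\sigma_i\le2\beta_k$ and $\sum(z_i/\sigma_i)^2\ge\|z\|^2/k\gg k$. The $Y_i$ remain independent after conditioning on $Y+Y'=z$, so Berry–Esseen gives
$$\mathbb P\big(W_k\le\|Y\|<W_k+1\mid Y+Y'=z\big)\ll\frac{\log k}{\sqrt k}.$$
Therefore
$$(\nu_k*\nu)(z)\ll k\cdot\frac1{Z\sqrt k}\cdot\frac{\log k}{\sqrt k}=\frac{\log k}Z.$$

**Step 2: smoothing.**

Let $\rho_k$ be the convolution of $\nu_k$ with the uniform probability measure on $\prod_i\{0,\dots,b_i-1\}$. It is supported on $\prod_i[0,\ell_i/5]$. Put
$$S_k=\operatorname{supp}(\rho_k*\rho_k)+\mathcal C_k,\qquad S_k'=\operatorname{supp}(\rho_k*\bar\rho_{k+2})+\mathcal C_k .$$
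Both sets lie in $\Gamma_k$. Since $\sum b_i/\sigma_i<\infty$, they also lie in slabs of the above kind. Thus
$$|S_k|\ll Z_k,\quad|S_k'|\ll Z_k',\quad\rho_k*\rho_k\ll\frac{\log k}{Z_k},\quad\rho_k*\bar\rho_{k+2}\ll\frac{\log k}{Z_k'}.\tag{5}$$

Let $\kappa_i$ be the self-convolution of the uniform measure on $\{0,\dots,b_i-1\}$. It is unimodal with maximum $1/b_i$, so $\sum_z\min_{0\le c\le2}\kappa_i(z-c)\ge1-2/b_i$. It follows that
$$\sum_z\min_{c\in\mathcal C_k}(\rho_k*\rho_k)(z-c)\ge\prod_i(1-2/b_i)\gg1 .$$
By (5), for a small absolute constant $\eta>0$, the set
$$S_k^\circ=\Big\{z:\min_{c\in\mathcal C_k}(\rho_k*\rho_k)(z-c)\ge\eta/Z_k\Big\}\subseteq S_k$$
has $\gg Z_k/\log k$ elements.

**Step 3: random translates.**

Let $M_k=k\log^3k$. Independently for each large even $k$, form $\Theta_k\subseteq\Gamma_k$ by including each point independently with probability
$$\theta_k=\big(M_k/(Z_k|\Gamma_k|)\big)^{1/2}.$$
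Since $|\Gamma_k|/Z_k\ge e^{-2k}\prod_{i\le k}\beta_i$, we have $\theta_k|\Gamma_k|\ge100^k$ for large $k$.

We claim that, with probability $1-O(k^{-2})$, the following hold for all $u\in\Gamma_k$. Here the $i$th coordinate is reduced modulo $\ell_i$.
$$\begin{aligned}
\#\{(t,t')\in\Theta_k^2:u-t-t'\in S_k\}&\ll M_k\log k,\\
\#\{(t,t')\in\Theta_k^2:u-t-t'\in S_k^\circ\}&\gg M_k/\log k,\\
\#\{(t,t')\in\Theta_k\times\Theta_{k+2}:u-t-\bar t'\in S_k'\}&\ll M_k\log^2k.
\end{aligned}\tag{6}$$

The first two conditions define regular directed graphs on $\Gamma_k$, from which we delete the loops. The third defines a biregular graph directed from $\Gamma_k$ to $\Gamma_{k+2}$. The first graph has $\mu\ll M_k$ and the second has $\mu\gg M_k/\log k$. By (4) and (5), the third has
$$\mu=\theta_k\theta_{k+2}|\Gamma_{k+2}||S_k'|\ll M_k\sqrt{\beta_{k+1}\beta_{k+2}}\ll M_k\log k .$$
By regularity, all in-weights and out-weights are $O(100^{-k}M_k\log k)$, and hence at most $10^{-k}$. At most $2^k|S_k|$ vertices carried a loop, and the expected number of these in $\Theta_k$ is at most $e^{-k}$.

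Apply Lemma 2 with $L=M_k$ and with $D$ a large constant multiple of $\log k$. Apply (2), with the same $D$, to the vertices that carried a loop. A union bound over the $e^{O(k\log k)}$ values of $u$ proves the claim. By the Borel–Cantelli lemma, we may fix the sets $\Theta_k$ so that (6) holds for all large even $k$.

For a large constant $C$, define
$$\omega_k(f)=\Big(\frac{CZ_k\log k}{M_k}\Big)^{1/2}\sum_{t\in\Theta_k}\rho_k(f-t),$$
with no reduction modulo the $\ell_i$. This function has the required support.

A pair $(t,t')$ contributes to $g_k(u+\ell\alpha-c)$ only if $u+\ell\alpha-t-t'\in S_k$. Such a pair is counted in the first line of (6), and it determines $\alpha$ because $S_k\subseteq\Gamma_k$. This gives (a) for $g_k$, and (5) then gives (b). The argument for $g_k'$ is the same, using (4) and the third line of (6). Finally, each pair counted in the second line of (6) contributes at least $C\eta(\log k)/M_k$ to the sum in (c). ∎

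## 4. A compatible sequence of algebraic bases

For $j\ge1$, *epoch $j$* is the set of integers $s$ with $j!\le s<(j+1)!$. It has $n_j=j\cdot j!$ elements. Write $j(s)$ for the epoch containing $s$, and note that $j(s)=o(\log s)$.

For each epoch choose a prime between $e^{100n_j^2}$ and $2e^{100n_j^2}$, and let $p_s$ be the prime of epoch $j(s)$. Then
$$25s^2\le\log p_s\le s^{2+o(1)}.\tag{7}$$
Let $G_s=\prod_{r\le s}\mathbb F_{p_r}^2$, with coordinates $x_1,\dots,x_{2s}$. We call $x_{2r}$ the $r$th *input* and $x_{2r-1}$ the $r$th *output*.

**Proposition 4.** *There are sets $P_s=P_s^-\times U_s\subseteq G_{s-1}\times\mathbb F_{p_s}^2=G_s$ such that:*

(a) *$P_s+P_s=G_s$;*

(b) *every element of $G_s$ has at most $s^{o(1)}$ representations in $P_s+P_s$, and at most $s^{o(1)}$ in $P_s+P_{s+1}^-$;*

(c) *at most three elements of $U_s$ have any given input;*

(d) *if $r<s$ and $v\in G_r$, there are at most $e^{O(s)}$ pairs $(x,x')\in P_s\times P_r$ such that $(x_1,\dots,x_{2r})+x'=v$ and the inputs $r+1,\dots,s$ of $x$ take prescribed values.*

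*Proof.* **Blocks.** We define partitions $\Pi_s$ of $\{1,\dots,s\}$. Each block lies in one epoch and has size $d\cdot i!$ with $1\le d\le i$. We call $i$ its *level*.

Start with $\Pi_1=\{\{1\}\}$. To form $\Pi_{s+1}$, first check whether some epoch has at least two blocks of $\Pi_s$ of the same level. If so, choose one such epoch and level, and merge a largest block there with another one. Then, in either case, add the block $\{s+1\}$.

By induction, each epoch has at most one block with $d>1$ at each level. So every merge joins blocks of sizes $d\cdot i!$ and $i!$, and the new size again has the required form.

Suppose no merge is possible in $\Pi_s$. Then the block sizes in each epoch form the factorial-base expansion of their sum. Each completed epoch is therefore a single block, and $|\Pi_s|\le2j(s)-1$. If a merge is possible, then $|\Pi_{s+1}|=|\Pi_s|$. Hence, for all $s$,
$$|\Pi_s|\le2j(s).\tag{8}$$

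**Fields.** For each block $I$, with prime $p$, we make the vector space $\mathbb F_p^I$ into a field. A singleton gets the usual structure. When blocks of sizes $d\cdot i!$ and $i!$ merge, embed $F_0=\mathbb F_{p^{i!}}$ in both of their fields. Their direct sum is then an $F_0$-space of dimension $d+1$. Identify it $F_0$-linearly with the extension of $F_0$ of degree $d+1$.

**Parabolas.** In each block field $F$, fix $\varepsilon\ne\pm2$ such that $1-\varepsilon^2$ is a non-square. This is possible because $1-\varepsilon^2$ is a square for at most $(|F|+3)/2$ values of $\varepsilon$.

For $\gamma,\gamma'\in\{1-\varepsilon,1,1+\varepsilon\}$ we have $\gamma\gamma'(\gamma+\gamma')\ne0$. Subject to $\xi+\xi'=a$, the equation $\xi^2/\gamma+\xi'^2/\gamma'=b$ is equivalent to
$$(\gamma'\xi-\gamma\xi')^2=\gamma\gamma'\big((\gamma+\gamma')b-a^2\big).$$
So the system has at most two solutions. It is soluble for at least one of $(\gamma,\gamma')=(1,1)$ and $(1-\varepsilon,1+\varepsilon)$. Thus the three graphs of $\xi\mapsto\xi^2/\gamma$ form a basis of $F^2$ with at most $18$ representations of each element.

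A *state* of epoch $j$ is a non-empty partition obtained by restricting some $\Pi_s$ to that epoch. There are at most $2n_j$ states, ordered by time. For a state $\Pi$ with underlying set $I$, let $\mathcal F_\Pi$ be the family of maps $\mathbb F_p^I\to\mathbb F_p^I$ that act on each block as one of its three maps $\xi^2/\gamma$.

Below we choose a scalar $\zeta_\Pi\in\mathbb F_p^\times$ for each state. Associate with $\Pi$ the union of the graphs, from inputs to outputs, of the maps $\zeta_\Pi\Phi$ with $\Phi\in\mathcal F_\Pi$. Let $P_s$ be the product of these sets over the states at time $s$.

Then $P_s$ is a product over the blocks of $\Pi_s$, one of which is $\{s\}$. This gives the factorisation $P_s^-\times U_s$, and parts (a) and (c). By (8) it also gives the first half of (b).

**Choice of the scalars.** Call a homogeneous quadratic map from an $m$-dimensional space to itself *nondegenerate* if it has no non-trivial zero over the algebraic closure. We use two standard facts.

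* If $\Psi$ is nondegenerate, then $\Psi$ plus any affine map has at most $2^m$ zeros. There are no zeros at infinity, so the zero set is finite and Bézout's theorem applies.
* If $\Psi$ is nondegenerate and $\Phi$ is any homogeneous quadratic map, then $\zeta\Phi+\Psi$ is nondegenerate for all but at most $m2^{m-1}$ values of $\zeta$. Indeed, degeneracy is equivalent to the vanishing of the resultant, a polynomial of degree $m2^{m-1}$ in the coefficients [Jo]. The resultant does not vanish at $\zeta=0$.

On a product of finite fields, the map $\xi\mapsto\xi^2/\gamma$ with $\gamma$ a unit is nondegenerate over any common subfield. This is because the algebra has no non-zero nilpotents after extension of scalars.

For $I'\subseteq I$, let $\Phi|_{I'}$ be obtained from $\Phi$ by setting the inputs outside $I'$ to zero and discarding the outputs outside $I'$. Choose the scalars of an epoch in order of time, subject to two conditions.

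(i) For each earlier state $\Pi'$, with underlying set $I'$, and all $\Phi\in\mathcal F_\Pi$ and $\Psi\in\mathcal F_{\Pi'}$, the map $\zeta_\Pi\Phi|_{I'}+\zeta_{\Pi'}\Psi$ is nondegenerate over $\mathbb F_p$.

(ii) If $\Pi'$ immediately precedes $\Pi$ and a merge takes place between them, then the restrictions of these maps to the merged block are nondegenerate over the field $F_0$ of that merge.

These conditions exclude at most $4n_j^2\,18^{n_j}<p-1$ values of $\zeta_\Pi$, so the choice is possible.

**Proof of (d).** Fix the graphs containing $x$ and $x'$, in at most $9^s$ ways, and consider each epoch separately. If the epoch has no element $\le r$, all its inputs are prescribed. If its states at times $r$ and $s$ coincide, there are at most two solutions per block.

Otherwise, use the input equations to eliminate the inputs of $x'$. The output equations then form a quadratic system whose leading part is the map in (i). So there are at most $2^{|I'|}$ solutions. This proves (d).

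**Proof of the second half of (b).** Fix the graphs, in at most $9^{2j(s)}$ ways. The equation splits over the blocks of $\Pi_{s+1}$ other than $\{s+1\}$.

On an unchanged block it is a quadratic equation in one variable over the block field. Its leading coefficient is non-zero: by (i) if the state has changed, and because $\gamma+\gamma'\ne0$ otherwise. On the merged block, if there is one, (ii) gives at most $2^{d+1}\le2^{j(s)+1}$ solutions. By (8), the total is $e^{O(j(s))}=s^{o(1)}$. ∎

## 5. The construction

### Digits

Put $q_{2s-1}=q_{2s}=p_s$. We use the mixed radix $\ell_1,q_1,\ell_2,q_2,\dots$. Define
$$B_i=\prod_{t\le i}\ell_tq_t,\qquad Q_s=B_{2s},\qquad K_s=\ell_{2s-1}\ell_{2s},\qquad N_s=p_{s+1}Q_s .$$
Regard the coordinates of $x\in G_s$ as integers $0\le x_i<q_i$. For $f\in\mathbb N^{2s}$ and $h\in\mathbb N$, put
$$[x]=\sum_{i\le2s}x_i\ell_iB_{i-1},\qquad\langle f,h\rangle=\sum_{i\le2s}f_iB_{i-1}+hQ_s .$$
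We have $Q_s=K_sp_s^2Q_{s-1}$, and
$$\text{the $r$th input has place value }K_rN_{r-1}.\tag{9}$$

For $s\ge s_0$, where $s_0$ is a large constant, let
$$J_s=\mathbb Z\cap[p_{s+1}/4,\ N_{s+1}/Q_s],\qquad V_s=\{1,\dots,s^s\}\times\operatorname{supp}\omega_{2s}\times J_s .$$
We shall choose a labelling $\lambda_s:P_s^-\to\{1,\dots,s^s\}$ and a set $R_s\subseteq V_s$. For $x=(x^-,y)\in P_s^-\times U_s$, write $\lambda_s(x)=\lambda_s(x^-)$. *Stage $s$* of the basis is
$$A_s=\big\{[x]+\langle f,h\rangle:\ x\in P_s,\ (\lambda_s(x),f,h)\in R_s\big\}.$$
Both $[x]$ and $\langle f,0\rangle$ are less than $Q_s$, so
$$A_s\subseteq[N_s/4,\ 2N_{s+1}].\tag{10}$$

### Targets and patterns

Put $k=2s$. Write an integer $0\le n\le4N_{s+2}$ as
$$n=\sum_{i\le k}(u_i+\ell_iv_i)B_{i-1}+n^*Q_s,\qquad u\in\Gamma_k,\quad v\in G_s,\quad n^*\in\mathbb N .$$
Consider the equation
$$n=\big([x]+\langle f,h\rangle\big)+\big([x']+\langle f',h'\rangle\big).$$
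The first summand comes from stage $s$. The second comes from stage $s$ (the *equal case*) or from stage $s+1$ (the *adjacent case*).

We have $f_i+f_i'+2<3\ell_i$ and $x_i+x_i'+2\le2q_i$, so all carries are at most $2$. The equation therefore holds if and only if there are $\alpha,c\in\mathcal C_k$ such that, with $c_0=0$,
$$f_i+f_i'=u_i+\ell_i\alpha_i-c_{i-1},\qquad x_i+x_i'+\alpha_i=v_i+q_ic_i\qquad(i\le k),\tag{11}$$
$$h+\tilde h=n^*-c_k .$$
In the equal case, $\tilde h=h'$. In the adjacent case, write $p=p_{s+1}$, $K=K_{s+1}$ and $y=(x'_{k+1},x'_{k+2})\in U_{s+1}$. Then
$$\tilde h=f'_{k+1}+\ell_{k+1}p\,f'_{k+2}+\ell_{k+1}y_1+Kp\,(y_2+ph').\tag{12}$$

Let $g=g_k$ in the equal case and $g=g_k'$ in the adjacent case. By (11), only the vectors $\alpha$ of Proposition 3(a) can occur. All of these lie in $\mathcal C_k$, because of the support of $g$.

For each such $\alpha$, list all representations of $v-\alpha$ in $P_s+P_s$ (equal case) or in $P_s+P_{s+1}^-$ (adjacent case). Each representation determines the labels $\lambda,\lambda'$ of the two summands, and determines $c$ through (11). It therefore gives a *target*
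$$(\lambda,\lambda',z,H),\qquad z=u+\ell\alpha-(0,c_1,\dots,c_{k-1}),\quad H=n^*-c_k .$$
The *pattern* of $n$ is the list of these targets, with multiplicity.

Different vectors $\alpha$ give different $z$. By Proposition 4(b), each $\alpha$ gives at most $s^{o(1)}$ targets. So Proposition 3(a) and (b) yield
$$\#\{\text{targets}\}\le s^{1+o(1)},\qquad\sum_{\text{targets}}g(z)\le s^{o(1)}.\tag{13}$$

A pattern is determined by $u$, by $n^*$, and by a list of at most $s^{1+o(1)}$ quadruples $(\alpha,c,\lambda,\lambda')$. There are $e^{O(s\log s)}$ possibilities for $u$ and for each quadruple. By (7), there are at most $\exp(s^{2+o(1)})$ possibilities for $n^*$. Hence, over all $n$ and all labellings, *there are at most $\exp(s^{2+o(1)})$ patterns*. This is far fewer than the number of values of $n$, which exceeds $\exp(s^3)$.

### The random choices

Fix an integer $T=T_s$, with $s^2\le T\le s^{2+o(1)}$, such that:

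* there are at most $e^T$ patterns in each case;
* $|V_s|+|V_{s+1}|\le e^T$;
* $Q_s\le e^{sT}$.

Put $D=\lceil4T/s^2\rceil$, so that $D\le s^{o(1)}$.

Choose the values of $\lambda_s$ uniformly at random. Put $(\lambda,f,h)\in V_s$ into $R_s$ with probability
$$\pi_s(\lambda,f,h)=20\sqrt{T_s}\;\omega_{2s}(f)\,h^{-1/2}.$$
All these choices, for all $s$, are independent. By (7) we have $\pi_s\le e^{-10s^2}$, provided $s_0$ is large.

## 6. Proof of Theorem 1

Each of the next three lemmas holds with probability $1-O(s^{-2})$.

**Lemma 5 (equal stages).** *Every integer has at most $s^{2+o(1)}$ representations in $A_s+A_s$. Every $n\in[N_s,N_{s+1})$ has at least one.*

*Proof.* Fix a pattern for the equal case. For distinct vertices of $V_s$, draw an arc from $(\lambda,f,h)$ to $(\lambda',f',h')$ if $(\lambda,\lambda',f+f',h+h')$ is a target.

Each vertex has at most one in-neighbour and one out-neighbour per target, so all in-weights and out-weights are at most $e^{-s^2}$. Since $\sum_{h+h'=H}(hh')^{-1/2}\ll1$, (13) gives $\mu\le s^{2+o(1)}$. By Lemma 2 with $L=3T$, except with probability $2e^{-3T}$, at most $s^{2+o(1)}$ arcs lie in $R_s$. We take a union bound over the patterns.

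Every representation of $n$ is determined by a target in its pattern, together with either an arc in $R_s$ or a pair of equal vertices. An arc determines $z$, so it belongs to at most $s^{o(1)}$ targets. Each target admits at most one pair of equal vertices. This proves the upper bound.

Now suppose that the pattern comes from some $n\in[N_s,N_{s+1})$. Each target has $p_{s+1}-2\le H\le N_{s+1}/Q_s$. So $J_s$ contains all integers in $[H/3,2H/3]$, and
$$\sum_{h,h'\in J_s,\ h+h'=H}(hh')^{-1/2}\ge\frac12 .$$
By Proposition 4(a), each $\alpha$ in Proposition 3(a) gives at least one target. Different $\alpha$ give disjoint sets of arcs. Proposition 3(c) therefore yields $\mu\ge200T-1$, where the $1$ accounts for the omitted loops.

By Lemma 2, some arc lies in $R_s$ except with probability $e^{-3T}$. By (11), such an arc gives a representation of every $n$ with this pattern. A union bound over the patterns completes the proof. ∎

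**Lemma 6 (adjacent stages).** *Every integer has at most $s^{2+o(1)}$ representations in $A_s+A_{s+1}$.*

*Proof.* Fix a pattern for the adjacent case. Draw an arc from $(\lambda,f,h)\in V_s$ to $(\lambda',f',h')\in V_{s+1}$ if $(\lambda,\lambda',f+\bar f',h+\tilde h)$ is a target for some $y\in U_{s+1}$, with $\tilde h$ given by (12).

The arc and the target determine $y$, and each arc belongs to at most $s^{o(1)}$ targets. So it suffices to bound the number of arcs between $R_s$ and $R_{s+1}$.

Keep the notation $p,K$ of (12), and put $p'=p_{s+2}$. Fix a target and $f'$. As $(y,h')$ varies, each value of $y_2+ph'$ occurs at most three times, by Proposition 4(c). Also $0\le\ell_{k+1}y_1<Kp$. Hence only $O(1)$ pairs $(y,h')$ place $h=H-\tilde h$ in any given interval of length $Kp$.

We have $J_s\subseteq[p/4,Kp^2p']$ and $K\le p$. Summing only over terms with $h\in J_s$, we obtain
$$\sum_{y,h'}h^{-1/2}\ll p^{-1/2}+\sum_{1\le i\le pp'}(iKp)^{-1/2}\ll\sqrt{p'/K}.\tag{14}$$
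For fixed $h'$ there are at most $3p$ terms, so similarly
$$\sum_yh^{-1/2}\ll K^{-1/2}.\tag{15}$$

Since $h'\ge p'/4$, (13) and (14) give
$$\mu\ll\sqrt{T_sT_{s+1}}\sum_{\text{targets}}K^{-1/2}(\omega_k*\bar\omega_{k+2})(z)=\sqrt{T_sT_{s+1}}\sum_{\text{targets}}g_k'(z)\le s^{2+o(1)}.$$

A vertex of $V_{s+1}$ and a target determine $\lambda$ and $f$. By (13) and (15), every in-weight is therefore at most $s^{2+o(1)}K^{-1/2}$. This is at most $1$, because $K\ge s^8$.

A vertex of $V_s$ and a target determine $\lambda'$ and $\bar f'$. There are then $O(K)$ choices of $(f'_{k+1},f'_{k+2})$, and $O(1)$ choices of $h'$ for each. So every out-weight is at most $e^{-s^2}$.

Apply Lemma 2 with $L=3T$, and take a union bound over the patterns. ∎

**Lemma 7 (distant stages).** *Let $A^-=\bigcup_{s_0\le r\le s-2}A_r$. Every integer has at most $s^{2+o(1)}$ representations in $A_s+A^-$.*

*Proof.* By (10), $A^-\subseteq[0,2N_{s-1}]\subseteq[0,Q_s]$. For an integer $t$, put
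$$E(t)=\{x\in P_s:t-[x]\in A^-\}.$$
This set is empty unless $0\le t\le2Q_s$.

**Step 1: $|E(t)|\le e^{O(s)}$ for all $t$.** Fix $t$ and $r\le s-2$. Consider the solutions of
$$[x]+[x']+\langle f,h\rangle=t,\qquad x\in P_s,\ x'\in P_r,\ f\in\operatorname{supp}\omega_{2r},\ h\in J_r.\tag{16}$$
We claim that at most $e^{O(s)}\sqrt H$ of them have $h$ in a given interval of length $H\ge1$.

First, $[x]\in[t-2N_{r+1},t]$. By (9), the inputs $r+2,\dots,s$ of $x$ have $O(1)$ joint possibilities.

Second, $[x]$ lies in an interval of length $(H+2)Q_r$. By (9), the number of possibilities for input $r+1$ is
$$O\big(\min(p_{r+1},\,1+H/p_{r+1})\big)=O(\sqrt H).$$

Third, there are at most $9^{2r}$ possibilities for the carries below $Q_r$. As in (11), they determine $f$ and the sum $(x_1,\dots,x_{2r})+x'\in G_r$.

Proposition 4(d) now leaves $e^{O(s)}$ possibilities for $(x,x')$, and $h$ is then determined. This proves the claim.

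Condition on $\lambda_r$. The number of solutions of (16) with $(\lambda_r(x'),f,h)\in R_r$ is a weighted sum of the independent indicators that define $R_r$. By the claim with $H=1$, each weight is at most $e^{O(s)}$.

To bound the mean, note that $\pi_r(\lambda,f,h)\le s^{O(1)}h^{-1/2}$ and that $J_r$ is covered by $s^{O(1)}$ dyadic intervals. Applying the claim to each interval shows that the mean is at most $e^{O(s)}$.

By (1) with $L=s^4$, the sum is at most $e^{O(s)}$ except with probability $e^{-s^4}$. Since $\log Q_s\le s^{3+o(1)}$, a union bound over $r$ and $t$ completes Step 1.

**Step 2: for all $t$ and $\lambda$, only $O(T)$ elements of $E(t)$ have label $\lambda$.** Condition on a set $A^-$ satisfying Step 1. The labelling $\lambda_s$ is independent of $A^-$.

Project $E(t)$ to $P_s^-$. The expected number of points of the projection with label $\lambda$ is at most $e^{O(s)}s^{-s}\le e^{-3s}$. By (2), this number is less than $T$ except with probability $e^{-3sT}$. Since $Q_s\le e^{sT}$, we may take a union bound over $t$ and $\lambda$.

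For $x\in E(t)$ we have $[x]\in[t-2N_{s-1},t]$. By (9), the last input of $x$ has $O(1)$ possibilities. By Proposition 4(c), each point of the projection thus has $O(1)$ preimages in $E(t)$. This completes Step 2.

**Step 3: counting representations.** For each $h\in J_s$, the expected number of elements of $R_s$ with last coordinate $h$ is at most $e^{O(s\log s)}e^{-10s^2}\le e^{-s^2}$. By (2), except with probability $e^{-3T}$, there are fewer than $D$ such elements for every $h$.

Suppose that $n=[x]+\langle f,h\rangle+a'$, with $(\lambda_s(x),f,h)\in R_s$ and $a'\in A^-$. Then $0\le n-hQ_s<3Q_s$. So there are at most $3D$ possibilities for the vertex $(\lambda,f,h)\in R_s$. For each of them, $x$ is an element of $E(n-\langle f,h\rangle)$ with label $\lambda$. By Step 2, the number of representations is $O(DT)\le s^{2+o(1)}$. ∎

**Completion of the proof.** By the Borel–Cantelli lemma, we can fix an outcome for which Lemmas 5–7 hold for all $s\ge s_1$, for some $s_1\ge s_0$. Put
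$$A=\{0,1,\dots,N_{s_1}\}\cup\bigcup_{s\ge s_0}A_s .$$
By Lemma 5, $A$ is a basis.

The initial segment contributes a bounded amount to $r_A(n)$. Any other representation has summands in $A_s$ and $A_r$ for some $r\le s$. By (10), this forces $N_s/4\le n\le4N_{s+1}$. For a given $n$ there are $O(1)$ such values of $s$, and they tend to infinity with $n$.

By Lemmas 5–7, each such $s$ contributes at most $s^{2+o(1)}$ representations. By (7),
$$\log n\ge\log Q_s\ge\sum_{r\le s}50r^2\ge s^3 .$$
Therefore $r_A(n)\le(\log n)^{2/3+o(1)}$. ∎
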